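\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\II}{\mathcal I}
\newcommand{\DD}{\mathsf D}
\newcommand{\bb}{\mathfrak b}
\newcommand{\HH}{\overline H}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

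\begin{document}

\title[Homogenization of disordered oscillator lattices]{Stochastic homogenization of disordered oscillator lattices without a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove almost sure homogenization for lattices of coupled oscillators in weak stationary ergodic disorder, in every dimension. The class includes the discrete complex Ginzburg--Landau equation, the driven-dissipative Gross--Pitaevskii equation, and phase oscillators with arbitrary inertia. For data with small gradient, the rescaled phase converges for all times to the viscosity solution of a deterministic convex Hamilton--Jacobi equation. For i.i.d.\ natural frequencies the effective Hamiltonian is constant near the origin, however weak the disorder. This establishes, in infinite volume and for bounded disorder, the loss of superfluid stiffness predicted by Janot, Hyart, Eastham and Rosenow. The systems are not assumed to preserve any order. We replace the maximum principle by a comparison estimate with error $O(\sqrt t\,)$, obtained by averaging solutions in time and testing against slowly varying solutions of stationary adjoint equations.
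\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the large scale behavior of oscillator lattices in a random environment. A representative example is the discrete complex Ginzburg--Landau equation
\begin{equation}\label{CGL}
\dot\psi=(a+ib)\Delta\psi+\big(1+iV(x,\omega)\big)\psi-(1+ic)|\psi|^2\psi,\qquad t>0,\ x\in\Z^d,
\end{equation}
with a bounded stationary ergodic field $V$ of natural frequencies. More generally, each site carries a state $Z=(u,r)$, made of a phase $u\in\R$ and damped variables $r\in\R^m$, and
\begin{equation}\label{eq}
\dot Z(t,x)=f\big(Y[Z(t)](x)\big)+g\big(Y[Z(t)](x),\tau_x\omega\big).
\end{equation}
Here $Y[Z](x)$ lists the phase differences and the values of $r$ near $x$. The map $f$ describes a stable homogeneous medium and $g$ is the disorder. The assumptions are listed in Section~\ref{sec:main}.

Homogenization means that, almost surely, $\eps u(t/\eps,\lfloor y/\eps\rfloor)$ converges locally uniformly, whenever the rescaled initial phases do, to the viscosity solution \cite{CIL} of a deterministic Hamilton--Jacobi (HJ) equation
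\begin{equation}\label{eff}
\partial_t\overline u=\HH(\nabla\overline u)\qquad\text{in }(0,\infty)\times\R^d .
\end{equation}
The effective Hamiltonian $\HH(\theta)$ is the frequency at which the random medium oscillates when the mean phase gradient is $\theta$.

\subsection{Literature review}
The usual description of heterogeneous oscillatory media replaces \eqref{eq} by the equation $u_t=\Delta u+|\nabla u|^2+V$, which the Hopf--Cole transformation turns into a random Schr\"odinger problem \cite{SSK,BT,ME}. This reduction is formal. It discards terms whose cumulative effect is not controlled when the disorder is fixed and time and volume tend to infinity.

For the condensate model, which is \eqref{CGL} with $a=0$, Janot, Hyart, Eastham and Rosenow \cite{JHER} used perturbation theory and simulations to make the following prediction. In dimensions $d<4$, any amount of disorder makes the superfluid stiffness vanish in the thermodynamic limit. The stiffness is the quadratic response of the frequency to a twist of the phase.

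Rigorous results on phase dynamics mostly concern homogeneous media. Modulation equations were justified on long finite time intervals in \cite{DSSS}, and globally in time for bounded phase modulations in one dimension in \cite{JNRZ,AdR}. Heterogeneous media have been treated for chains of phase oscillators \cite{KE} and for localized radial defects \cite{KS}.

Stochastic homogenization of convex HJ equations is due to \cite{So,RT} in the first order case and to \cite{LS05,KRV} in the viscous case. Without convexity it may fail \cite{Zil}; see \cite{Jin} for a recent account. This theory rests on the comparison principle. The same is true of homogenization results for lattice systems. For instance, \cite{FIM} treats periodic Frenkel--Kontorova chains with inertia under an assumption that makes the dynamics monotone. We know of no homogenization theorem for \eqref{CGL} with random $V$, even when $d=1$.

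\subsection{Discussion of the main results}
Theorem~\ref{thm1} proves homogenization of \eqref{eq} in all dimensions, with no monotonicity and no mixing assumption. The disorder and the initial gradient must lie below a threshold that depends only on $f$. They are not sent to zero with $\eps$, and the convergence continues after \eqref{eff} has formed shocks. Theorem~\ref{thm2} shows that for i.i.d.\ frequencies $\HH$ is constant near the origin, so that the stiffness $\nabla^2\HH(0)$ vanishes. The effect is due to rare regions and occurs in every dimension, including $d\ge4$.

The main step is Proposition~\ref{comp}. It says that two initially ordered phases remain ordered up to an error $O(\sqrt t\,)$. The proof has two ingredients.

First, the medium does not depend on time, so a solution can be averaged over its time translates. An exponential average, which plays the role of a sup-convolution, is a subsolution. An arithmetic average is a supersolution. These inequalities hold after summation against a slowly varying positive weight, not pointwise.

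Second, the averages move slowly, so they nearly solve an implicit Euler scheme with a large step. The adjoint of one such step preserves the cone of slowly varying weights (Proposition~\ref{cone}), although its kernel need not be positive.

The same estimate gives a one-sided bound on second differences in time. From it we deduce that gradients never leave the region where the argument is valid.

Several devices come from elsewhere. Duality with linearized HJ equations is the adjoint method of Evans \cite{Ev}, and cones of log-Lipschitz functions are standard for transfer operators \cite{Li}. The passage from weak limits to convergence in mean follows Lions and Souganidis \cite{LS10}. The reduction to linear initial data is in the spirit of \cite{DK17}. The concave barrier placed on a hill of the potential in Section~\ref{sec:flat} adapts one of Davini and Kosygina \cite{DK}; the hill condition goes back to \cite{YZ}.

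\subsection{Outline of the paper}
Section~\ref{sec:main} states the results and Section~\ref{sec:prel} records three linear estimates. Section~\ref{sec:bounds} proves the comparison estimate and Section~\ref{sec:grad} the gradient bound. The two theorems are proved in Sections~\ref{sec:hom} and~\ref{sec:flat}. Appendix~\ref{app:lin} proves the linear estimates, and Appendix~\ref{app:ex} checks the assumptions in examples.

\section{Main results}\label{sec:main}

Let $(\tau_x)_{x\in\Z^d}$ be an ergodic measure preserving action on a probability space $(\Omega,\mathcal F,\PP)$. Fix integers $m\ge0$ and $R\ge1$, and let $\Lambda=\{-R,\dots,R\}^d$. We write $e=(1,0)\in\R\times\R^m$ and mark the two components of a vector by superscripts $u$ and $r$. For $Z=(u,r):\Z^d\to\R\times\R^m$ and $p\in\R^d$ set
\[
Y[Z](x)=\big(u(x+z)-u(x),\,r(x+z)\big)_{z\in\Lambda},\quad
[Z]=\sup_x|Y[Z](x)|,\quad Y_p=(p\cdot z,0)_{z\in\Lambda}.
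\]
We call $[Z]$ the \emph{size} of $Z$.

The maps $f$ and $g(\cdot,\omega)$ are defined on $\{|Y|\le1\}$ and take values in $\R^{1+m}$. We assume that $f\in C^3$, that $f(0)=0$, that $g$ is measurable in $\omega$, and that
\[
\|g(\cdot,\omega)\|_{C^2}\le\delta\qquad\text{for all }\omega .
\]
The linearization of the homogeneous system and its symbol are
\[
\LL Z(x)=f'(0)Y[Z](x)=\sum_{z\in\Lambda}L_zZ(x+z),\qquad L(k)=\sum_{z\in\Lambda}L_z\exp(ik\cdot z).
\]
Our hypotheses on $f$ are the following.
\begin{itemize}
\item[(F1)] (Symmetry) $f$ is invariant under the reflection $z\mapsto-z$ of $\Lambda$.
\item[(F2)] (Diffusive stability) $L(0)=\operatorname{diag}(0,N)$. The eigenvalues of $N$, and those of $L(k)$ for $k\in[-\pi,\pi]^d\setminus\{0\}$, have negative real part. The matrix $\DD=\frac12\sum_z(e\cdot L_ze)\,z\otimes z$ is positive definite.
\item[(F3)] (Nonlinear dispersion) The quadratic form $Q(p)=\frac12\,e\cdot f''(0)(Y_p,Y_p)$ is positive definite.
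\end{itemize}
When $0$ is a simple eigenvalue of $L(0)$, the block form in (F2) is obtained by adding a linear function of $r$ to $u$. If $Q$ is negative definite, one replaces $u$ by $-u$.

By the implicit function theorem, the system with $g=0$ has plane waves $(p\cdot x+H_0(p)t,\ r_0(p))$ for small $p$, where $r_0(p)=O(|p|^2)$ and $H_0(p)=Q(p)+O(|p|^3)$.

\begin{theorem}\label{thm1}
Assume (F1)--(F3). There are $\delta_0,\varrho>0$, depending only on $f$, with the following property. If $\delta\le\delta_0$, there are a deterministic convex Lipschitz function $\HH:\R^d\to\R$ and an event $\Omega_0$ of probability one such that, for every $\omega\in\Omega_0$:
\begin{enumerate}[(a)]
\item If $[Z_0^\eps]\le\delta_0$ and $\eps u^\eps_0(\lfloor\cdot/\eps\rfloor)\to\overline u_0$ locally uniformly, then the solutions $Z^\eps$ of \eqref{eq} with data $Z^\eps_0$ are global, and
\[
\eps u^\eps(t/\eps,\lfloor y/\eps\rfloor)\to\overline u(t,y)\quad\text{locally uniformly on }[0,\infty)\times\R^d .
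\]
Here $\overline u$ is the Lipschitz viscosity solution of \eqref{eff} with datum $\overline u_0$.
\item For $|\theta|\le\varrho$, the solution with datum $(\theta\cdot x,0)$ satisfies $u(t,x)/t\to\HH(\theta)$ for every $x$. Moreover $|\HH(\theta)-H_0(\theta)|\le2\delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Assume in addition that $g(Y,\tau_x\omega)=V(x,\omega)e$, where the variables $V(x,\cdot)$ are i.i.d., not almost surely constant, and bounded by $\delta_0$. Let $v^*=\esssup V(0,\cdot)$. Then $\HH(\theta)\ge v^*$ for $|\theta|\le\varrho$, and there is $\theta_0>0$ such that
\[
\HH(\theta)=v^*\qquad\text{for all }|\theta|\le\theta_0 .
\]
\end{theorem}

Example~\ref{exCGL} gives the following consequence.

\begin{cor}
Let $a\ge0$, $a+bc>0$ and $b\ne ac$. Let $V$ be i.i.d., nonconstant and small enough in $L^\infty$. For all sufficiently small $\theta$, the solution of \eqref{CGL} with datum $\exp(i\theta\cdot x)$ never vanishes, and almost surely
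\[
\lim_{t\to\infty}\frac{\arg\psi(t,x)}t=-c+\begin{cases}\esssup V&\text{if }b<ac,\\ \essinf V&\text{if }b>ac.\end{cases}
\]
For $V=0$ the limit is instead $-c+(ac-b)|\theta|^2+O(|\theta|^3)$.
\end{cor}

\begin{remark}
In \cite{JHER} the disorder is Gaussian, and a fixed total twist is imposed on a large finite box. Our result concerns bounded disorder and a twist per unit length, imposed in infinite volume. It does not address the finite-size scaling law proposed there.
\end{remark}

\section{Preliminaries}\label{sec:prel}

We denote the right-hand side of \eqref{eq} by $F[Z](x)=F_x(Y[Z](x))$. The equation is an ODE for $Z-Z(0)$ in $\ell^\infty$, so it has a unique solution as long as $[Z]<1$. Unless a subscript says otherwise, the constants $c,C>0$ depend only on $f$.

On the lattice, $\nabla$ is the forward difference gradient and $\la\Phi,Z\ra=\sum_x\Phi(x)\cdot Z(x)$. By (F1) and (F2),
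\begin{equation}\label{even}
\LL Z(x)=(0,Nr(x))+\tfrac12\sum_zL_z\big(Z(x+z)+Z(x-z)-2Z(x)\big).
\end{equation}
We set $X[Z](x)=Y[Z](x)-Y_{\nabla u(x)}$. This quantity is bounded by a sum of $|\nabla^2u|+|r|$ over a fixed neighborhood of $x$, times a constant.

Let $P_t$ be the convolution kernel of $\exp(t\LL)$, and let $\gamma_t$ be the heat kernel of $\DD:\nabla^2$ on $\R^d$. The next three statements are proved in Appendix~\ref{app:lin}.

\begin{lemma}\label{kernel}
There is $b_0>0$ such that, for $0\le b\le b_0$, $t\ge0$ and $j=0,1,2$,
\begin{equation}\label{ker}
\sum_x|\nabla^jP_t(x)|\exp(b|x|)\le C(1+t)^{-j/2}\exp(Cb^2t).
\end{equation}
For every $K>0$,
\begin{equation}\label{llt}
\lim_{t\to\infty}\sum_x|P_t(x)-\gamma_t(x)\,e\otimes e|\exp(K|x|/\sqrt t\,)=0 .
\end{equation}
\end{lemma}

\begin{lemma}\label{slow}
For every $\epsilon>0$ there are $\eta,C_\epsilon>0$ with the following property. Let $\dot W=\LL W+h$ on $[0,S)$, where $S\le\infty$ and $Y[W]$, $h$ are bounded. Let $\varpi(s,x)>0$ be integrable, with $|\partial_s\log\varpi|+|\nabla\log\varpi|\le\eta$. Then, in the norm of $L^2(\varpi)$,
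\[
\|X[W]\|^2\le\epsilon\|Y[W]\|^2+C_\epsilon\|h\|^2+C_\epsilon\sup_s\,[W(s)]^2\sum_x\varpi(0,x).
\]
\end{lemma}

For $0<M<1$, let $\KK_M$ be the convex cone of maps $\Phi=(\sigma,\varsigma):\Z^d\to\R\times\R^m$ such that
\begin{equation}\label{conedef}
|\sigma(x+z)-\sigma(x)|\le M\sigma(x)\quad\text{if }|z|=1,\qquad|\varsigma(x)|\le M\sigma(x).
\end{equation}
A \emph{test function} is an element of $\KK_M$ with $\sum_x\sigma(x)=1$. For a probability $\mu$ on $\Z^d$ let $m_x(\mu)=(\sum_y|y-x|^2\mu(y))^{1/2}$.

\begin{prop}\label{cone}
Let $M$ be small enough and let $\Theta=M^{-4}$. Let $AZ(x)=\LL Z(x)+B(x)Y[Z](x)$, where $\sup_x|B(x)|\le M^4$. For every test function of the form $\mu e$ there is a test function $\Phi=(\sigma,\varsigma)$ such that
\begin{equation}\label{adj}
\sigma e-\Theta A^*\Phi=\mu e .
\end{equation}
Moreover $m_x(\sigma)\le m_x(\mu)+C_M$ for every $x$.
\end{prop}

Suppose that a solution of \eqref{eq} has size at most $\kappa$ and that $\delta\le\kappa^2$. Then $h=F[Z]-\LL Z=O(\kappa^2)$, and
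\begin{equation}\label{duh}
Z(t)=P_{t-s}*Z(s)+\int_s^tP_{t-s'}*h(s')\,ds'.
\end{equation}
Since $P_t*e=e$, \eqref{ker} gives, for some $C_1\ge1$,
\begin{equation}\label{incr}
|u(t,x)-u(s,x)|\le C\kappa(1+|t-s|)^{1/2}+C\kappa^2|t-s|\le C_1(1+\kappa^2|t-s|).
\end{equation}

\section{Upper and lower bounds}\label{sec:bounds}

This section and the next are deterministic. Here we assume that $0<\kappa\le\kappa_0$ and $\delta\le\kappa^2$, and that all solutions have size at most $\kappa$. The threshold $\kappa_0$ will be decreased finitely many times. The constants $c,C$ do not depend on $\kappa$, which matters in Section~\ref{sec:grad}.

\subsection{Averages in time}
Fix $\beta_0>0$ such that $\beta_0\DD p\cdot p-Q(p)$ is positive definite, and let $\beta\in\{0,\beta_0\}$. Let $Z$ be a solution on $[0,S]$ and let $\chi\in C^2([0,S])$ satisfy $|\chi'|\le\kappa$. Define probability densities on $[0,S]$ by
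\[
\pi_x(s)\ \propto\ \exp\big(\beta u(s,x)-\chi(s)\big),
\]
and let $\E_x$ be the corresponding expectation. The \emph{average} $\bar Z=(\bar u,\bar r)$ is given by $\bar r(x)=\E_xr(\cdot,x)$ and
\[
\bar u(x)=\E_xu(\cdot,x)\ \text{ if }\beta=0,\qquad
\bar u(x)=\frac1\beta\log\Big(\kappa^2\!\int_0^S\!\exp(\beta u(s,x)-\chi(s))\,ds\Big)\ \text{ if }\beta=\beta_0 .
\]
We write $\E\dot u$ for the function $x\mapsto\E_x\dot u(\cdot,x)$, and we set
\[
v(x)=\Var_xY[Z](x),\quad \II(x)=\E_x(\partial_s\log\pi_x)^2,\quad \bb=\sup_x\big(\pi_x(0)+\pi_x(S)\big).
\]
Note that $\Var_x\dot u\le Cv$, and that $\II$ does not depend on $x$ when $\beta=0$.

\begin{lemma}\label{avg}
If $M$ and then $\kappa_0$ are chosen small enough, then $[\bar Z]\le2\kappa$, and every test function $\Phi=(\sigma,\varsigma)$ satisfies
\begin{align}
\la\Phi,F[\bar Z]\ra&\le\la\sigma,\E\dot u\ra-c\la\sigma,v\ra+C(\II+\bb)&&\text{if }\beta=0,\label{av0}\\
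\la\Phi,F[\bar Z]\ra&\ge\la\sigma,\E\dot u\ra-C(\|\chi''\|_\infty+\bb)&&\text{if }\beta=\beta_0.\label{av1}
\end{align}
Inequality \eqref{av0} also holds for exponentially decaying densities on $[0,\infty)$. It remains true if $Z$ is chosen between two solutions by a fair coin and $\E_x$ includes the average over the coin.
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $M$. Fix $x$ and let $\bar Y=\E_xY[Z](x)$. Denote by $\tilde Y$, $\tilde p$, $\tilde X$ the centered versions of $Y[Z](x)$, $\nabla u(x)$, $X[Z](x)$. Then $\tilde Y=Y_{\tilde p}+\tilde X$. Set $q(x)=\E_x|\tilde X|^2$, so that $q\le Cv$.

\emph{Step 1: expansion.} By Taylor's formula,
\[
\E_x\dot Z=F_x(\bar Y)+\tfrac12\E_xf''(0)(\tilde Y,\tilde Y)+O(\kappa v).
\]
The $u$-component of the middle term is $\E_xQ(\tilde p)+O(\sqrt{qv})$.

If $\beta=0$, then $Y[\bar Z](x)=\bar Y$. If $\beta=\beta_0$, let $\Delta_z=u(\cdot,x+z)-u(\cdot,x)$. Since $\pi_{x+z}$ is proportional to $\exp(\beta\Delta_z)\pi_x$,
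\begin{align*}
\bar u(x+z)-\bar u(x)&=\tfrac1\beta\log\E_x\exp(\beta\Delta_z)=\E_x\Delta_z+\tfrac\beta2\E_x(z\cdot\tilde p)^2+O(\sqrt{qv}+\kappa v),\\
\bar r(x+z)&=\E_xr(\cdot,x+z)+O(\sqrt{qv}).
\end{align*}
In both cases $Y[\bar Z](x)=\bar Y+O(v)$, so $[\bar Z]\le2\kappa$. By the definition of $\DD$,
\begin{equation}\label{expand}
\begin{aligned}
F^u[\bar Z](x)-\E_x\dot u&=\E_x\big(\beta\DD\tilde p\cdot\tilde p-Q(\tilde p)\big)+O(\sqrt{qv}+\kappa v),\\
F^r[\bar Z](x)-\E_x\dot r&=O(v).
\end{aligned}
\end{equation}
We have $\E_x|\tilde p|^2\ge cv-Cq$. Hence the first line of \eqref{expand} is at most $-cv+Cq$ when $\beta=0$, and at least $cv-Cq$ when $\beta=\beta_0$.

\emph{Step 2: the damped component.} Let $l=\partial_s\log\pi_x=\beta\dot u-\chi'$. Integration by parts gives
\[
\E_xl=O(\bb),\qquad \E_x\dot r=-\Cov_x(r,l)+O(\bb)=O(v+\II+\bb).
\]
It also gives
\[
\II=\beta\E_x(\dot u\,l)-\E_x(\chi'l)\le C\sqrt{v\II}+\E_x\chi''+C\bb,
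\]
so $\II\le C(v+\|\chi''\|_\infty+\bb)$. Since $|\varsigma|\le M\sigma$,
\[
|\la\varsigma,F^r[\bar Z]\ra|\le CM\la\sigma,v+\II+\bb\ra .
\]

\emph{Step 3: $q$ is small compared with $v$.} For a lag $a\in(0,S)$ and $0\le s\le S-a$, set
\[
W_a(s)=Z(s+a)-Z(s),\qquad\varpi_a(s,x)=\sigma(x)\pi_x(s)\pi_x(s+a).
\]
Then
\[
\la\sigma,v\ra=\int_0^S\|Y[W_a]\|^2_{L^2(\varpi_a)}\,da,\qquad
\la\sigma,q\ra=\int_0^S\|X[W_a]\|^2_{L^2(\varpi_a)}\,da .
\]
We have $|\dot W_a-\LL W_a|\le C\kappa|Y[W_a]|$, and the logarithmic derivatives of $\varpi_a$ are $O(M+\kappa)$. Given $\epsilon$, Lemma~\ref{slow} therefore applies once $M$ and $\kappa_0$ are small. Integrating it in $a$ yields
\[
\la\sigma,q\ra\le(\epsilon+C_\epsilon\kappa^2)\la\sigma,v\ra+C_\epsilon\bb .
\]
Choose $\epsilon$, then $M$, then $\kappa_0$. The multiples of $\la\sigma,v\ra$ from Steps 2 and 3 are absorbed by the term $c\la\sigma,v\ra$ from Step 1. This proves \eqref{av0} and \eqref{av1}.

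Nothing changes when $S=\infty$. For two solutions $Z^1,Z^2$, apply Step 3 to $Z^i(s+a)-Z^j(s)$ and average over $i,j$.
\end{proof}

From now on $M$ is fixed so that Lemma~\ref{avg} and Proposition~\ref{cone} hold. We also require that $\Theta\kappa_0^2\le1$, and that $|F_x'(Y)-f'(0)|\le M^4$ for $|Y|\le2\kappa_0$.

\subsection{Comparison}
Let $Z^0,\dots,Z^k$ have size at most $2\kappa$, with bounded differences $u^j-u^{j-1}$. We call this sequence a \emph{subsolution with errors $\epsilon_j$} if
\[
\la\sigma,u^j-u^{j-1}\ra\le\Theta\la\Phi,F[Z^j]\ra+\epsilon_j,\qquad1\le j\le k,
\]
for every test function $\Phi=(\sigma,\varsigma)$. For a \emph{supersolution} the inequality is reversed and $\epsilon_j$ is subtracted.

\begin{lemma}\label{dual}
Let $(Z^j)$ be a subsolution and $(W^j)$ a supersolution, with phases $u^j,w^j$. Let $\epsilon$ be the sum of all their errors. For every $x$ there is a probability $\mu$ with $m_x(\mu)\le C(1+k)$ and
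\[
(u^k-w^k)(x)\le\la\mu,u^0-w^0\ra+\epsilon+C .
\]
\end{lemma}

\begin{proof}
By the mean value theorem, $F[Z^j]-F[W^j]=A_j(Z^j-W^j)$ for an operator $A_j$ as in Proposition~\ref{cone}. Let $\mu_k$ be the probability proportional to $(1+M)^{-|y-x|_1}$. Given $\mu_j$, solve \eqref{adj} with $A_j$ and $\mu_j$ to obtain $\Phi_j=(\sigma_j,\varsigma_j)$, and put $\mu_{j-1}=\sigma_j$. All second moments are finite, so we may sum by parts:
\[
\la\mu_j,u^j-w^j\ra=\la\sigma_j,u^j-w^j\ra-\Theta\la\Phi_j,F[Z^j]-F[W^j]\ra .
\]
The right-hand side is at most $\la\mu_{j-1},u^{j-1}-w^{j-1}\ra$ plus the errors of step $j$. Also $(u^k-w^k)(x)\le\la\mu_k,u^k-w^k\ra+C$, because $u^k-w^k$ is Lipschitz. Take $\mu=\mu_0$.
\end{proof}

A configuration $W$ is an \emph{upper barrier at level $\lambda$} if $[W]\le\kappa$, $|\lambda|\le C_1\kappa^2$, and $\la\Phi,F[W]\ra\le\lambda$ for all test functions $\Phi$. For a \emph{lower barrier} the last inequality is reversed.

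\begin{prop}\label{comp}
Let $T>0$ and $0\le h\le T/2$. Let $Z$ and $\hat Z$ be solutions on $[0,T]$ and $[0,T+h]$, respectively. For every $x$ there is a probability $\mu$ with $m_x(\mu)\le C(1+T)$ and
\begin{multline}\label{compeq}
u(T,x)-\frac{\hat u(T+h,x)+\hat u(T-h,x)}2\\
\le\la\mu,u(0)-\hat u(0)\ra+C\Big(1+\kappa^2\sqrt T+\frac{h^2}T\Big).
\end{multline}
When $h=0$, one may replace $\hat u(t)$ by $w+\lambda t$, where $w$ is the phase of an upper barrier at level $\lambda$. One may instead replace $u(t)$ by $w+\lambda t$ for a lower barrier.
\end{prop}

\begin{proof}
Let $n=1+\kappa^2\sqrt T$ and $\ell=2n/\kappa^2$. If $T\le8\ell$, then \eqref{incr} gives the claim with $\mu=\delta_x$. So assume $T>8\ell$.

\emph{Step 1: kernels.} Let $A_0=2\beta_0C_1+2$ and
\[
\chi_t(s)=A_0\sqrt{n^2+\kappa^4(s-t)^2}.
\]
Then $|\chi_t'|\le A_0\kappa^2\le\kappa$ and $0\le\chi_t''\le A_0\kappa^4/n$. Consider a solution on $[0,S]$, a time $t\in[\ell,S-\ell]$, and the average with $\chi=\chi_t$. By \eqref{incr},
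\[
c\exp(-A_0n)\le\kappa^2\int_0^S\exp\big(\beta(u(s,x)-u(t,x))-\chi_t(s)\big)\,ds\le C,
\]
and therefore
\[
\pi_x(s)\le C\kappa^2\exp\big(-\kappa^2(|s-t|-\ell)\big)\qquad\text{for }|s-t|\ge\ell .
\]
For both values of $\beta$ it follows that
\begin{equation}\label{close}
|\bar u(x)-u(t,x)|\le Cn .
\end{equation}
Define
\[
E(t)=\frac{\kappa^4}n+n\kappa^2\Big(\exp\big(-\tfrac{\kappa^2}2(t-\ell)\big)+\exp\big(-\tfrac{\kappa^2}2(S-\ell-t)\big)\Big).
\]
The bounds above give
\begin{equation}\label{Eb}
\|\chi_t''\|_\infty+\bb+\sum_{s\in\{0,S\}}|u(s,x)-\bar u(x)|\,\pi_x(s)\le CE(t).
\end{equation}
The function $E$ changes by a bounded factor over time $2\Theta$, and $\int_\ell^{S-\ell}E\le Cn$ if $S\le2T$. Let $k$ be the largest integer with $k\Theta\le T-2\ell$.

\emph{Step 2: the subsolution.} Let $Z^+(t)$ be the average of $Z$ with $S=T$, $\beta=\beta_0$ and $\chi=\chi_t$. Then
\[
\beta\,\partial_tu^+=\E_x\chi_t'=\beta\E_x\dot u+O(\bb),\qquad
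\beta\,\partial_t^2u^+=\Var_x\chi_t'-\E_x\chi_t''\ge-A_0\kappa^4/n .
\]
Hence $u^+(t)-u^+(t-\Theta)\le\Theta\,\E\dot u+CE(t)$. By \eqref{av1}, the sequence $Z^+(\ell+j\Theta)$, $0\le j\le k$, is a subsolution with total error at most $Cn$.

\emph{Step 3: the supersolution.} Now take $\beta=0$, $S=T+h$ and the solution $\hat Z$, whose phase we write as $u$ in this step. A superscript $t$ refers to the density $\pi^t\propto\exp(-\chi_t)$. Let $U(t)=\E^tu$. Integration by parts and \eqref{Eb} give
\[
\II^t\le CE(t),\qquad U'(t)=\Cov^t(u,\chi_t')=\E^t\dot u+O(E(t)).
\]
Moreover $|\partial_t\E^t\dot u|=|\Cov^t(\dot u,\chi'_t)|\le C\sqrt{v^t\II^t}$. For $|t'-t|\le2\Theta$ we have $\pi^{t'}\le C\pi^t$, and so $v^{t'}\le Cv^t$. Consequently
\begin{equation}\label{Uprime}
U'(t')=\E^t\dot u+O\big(\sqrt{v^tE(t)}+E(t)\big),\qquad|t'-t|\le2\Theta .
\end{equation}

Put $\alpha=h/T$ and $t_j^\pm=\ell+(1\pm\alpha)j\Theta$. These times lie in $[\ell,S-\ell]$ for $0\le j\le k$. Let $W^j$ be the average of $\hat Z$ with respect to $\frac12(\pi^{t_j^+}+\pi^{t_j^-})$, and let $\E,v,\II,\bb$ refer to this mixture. Set $E_j=E(t_j^+)+E(t_j^-)$. Since $\II$ is a convex functional of the density, $\II+\bb\le CE_j$. We also have
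\[
v^{t_j^\pm}\le2v,\qquad|\E^{t_j^+}\dot u-\E^{t_j^-}\dot u|\le C\sqrt v .
\]
The phase of $W^j$ is $w^j=\frac12(U(t_j^+)+U(t_j^-))$. By \eqref{Uprime},
\[
w^j-w^{j-1}=\Theta\,\E\dot u+O\big(\alpha\sqrt v+\sqrt{vE_j}+E_j\big).
\]
The terms containing $v$ are absorbed by $c\la\sigma,v\ra$ in \eqref{av0}. Thus $(W^j)$ is a supersolution with errors $C(\alpha^2+E_j)$. Their sum is at most $C(n+h^2/T)$.

\emph{Step 4: conclusion.} Apply Lemma~\ref{dual}. The times $\ell$, $\ell+k\Theta$ and $t_k^\pm$ are within $C\ell$ of $0$, $T$ and $T\pm h$, respectively. By \eqref{close} and \eqref{incr}, replacing the averages by the values of the solutions at the latter times costs $Cn$. This proves \eqref{compeq}.

For a barrier $W$, use the sequence $W+\lambda(\ell+j\Theta)e$, which is a supersolution or a subsolution without error.
\end{proof}

\section{Gradient estimates}\label{sec:grad}

We now show that the size restriction of Section~\ref{sec:bounds} holds for all time.

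\begin{prop}\label{grad}
If $\kappa_0$ is small enough, $\kappa\le\kappa_0$, $\delta\le\kappa^3$ and $[Z(0)]\le\kappa^3$, then the solution of \eqref{eq} is global and $[Z(t)]\le\kappa$ for all $t\ge0$.
\end{prop}

\begin{proof}
Suppose that $[Z(t)]$ reaches $\kappa$ for the first time at $t_*$.

\emph{Step 1: increments in time.} For $h\le t\le t_*$ let
\[
J(h,t)=\sup_x\big(u(t,x)-u(t-h,x)\big).
\]
We claim that
\begin{equation}\label{J}
J(h,t)\le C(\kappa^2h)^{2/3}+C\kappa^3h\qquad\text{for }h\ge\kappa^{-2}.
\end{equation}
Apply Proposition~\ref{comp} to $Z$ and a time translate of $Z$. Apply it also to $Z$ and the upper barrier $Z(0)$, whose level is $C\kappa^3$. For $h\le s\le t$ we get
\begin{equation}\label{J2}
J(h,t)\le J(h,s)+C(1+\kappa^2\sqrt{t-s}\,),\qquad J(h,h)\le C\kappa^3h+C(1+\kappa^2\sqrt h\,).
\end{equation}
Let $n=\kappa^2h\ge1$ and $T=n^{4/3}\kappa^{-4}$. Then $T\ge2h$ and $\kappa^2\sqrt T=h^2/T=n^{2/3}$.

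If $t-h\le T$, then \eqref{J} follows from \eqref{J2}. Otherwise, apply \eqref{compeq} with both solutions equal to $Z(t-h-T+\cdot)$:
\[
u(t-h)-u(t-2h)\le\tfrac12\big(u(t)-u(t-2h)\big)+Cn^{2/3}.
\]
Together with \eqref{J2} for $s=t-h$, this gives
\[
J(h,t)\le\tfrac12J(2h,t)+Cn^{2/3}.
\]
We keep doubling $h$ until the first case occurs. Since $\sum_j2^{-j}(2^jn)^{2/3}\le Cn^{2/3}$, we obtain \eqref{J}.

\emph{Step 2: compactness.} Use \eqref{duh} with $s=\max(0,t-\kappa^{-2})$, and \eqref{ker}. This gives $|\nabla^2Z|\le C\kappa^2|\log\kappa|$ on $[0,t_*]$. By \eqref{even} and the stability of $N$, the same bound holds for $r$. Thus, uniformly as $\kappa\to0$,
\begin{equation}\label{fast}
X[Z]=o(\kappa),\qquad(F[Z]-\LL Z)^u=Q(\nabla u)+o(\kappa^2).
\end{equation}
By \eqref{ker}, $\sum_x|\nabla P_t(x+z)-\nabla P_t(x)|\le C|z|^{1/2}(1+t)^{-3/4}$. The same use of \eqref{duh} therefore gives
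\begin{equation}\label{holder}
|\nabla u(t,x+z)-\nabla u(t,x)|\le C\kappa(\kappa|z|)^{1/2}.
\end{equation}
Finally, \eqref{duh} with $s=0$ gives
\begin{equation}\label{early}
|\nabla u(t,x)|\le C(\kappa^3+\kappa^2\sqrt t\,).
\end{equation}

If the proposition is false, such times $t_*$ exist along a sequence $\kappa\to0$, with media and data depending on $\kappa$. After a translation, \eqref{fast} gives $|\nabla u(t_*,0)|\ge c\kappa$. By \eqref{early} we may assume that $\kappa^2t_*\to s_0\in(0,\infty]$. By \eqref{incr}, a subsequence of the functions
\[
(s,y)\mapsto u(t_*+s/\kappa^2,\lfloor y/\kappa\rfloor)-u(t_*,0)
\]
converges locally uniformly on $(-s_0,0]\times\R^d$ to some $w$. By \eqref{holder}, the rescaled gradients $\kappa^{-1}\nabla u$ converge locally uniformly to $\nabla w$. Hence $|\nabla w|\le1$ and $\nabla w(0,0)\ne0$.

Using \eqref{llt} and \eqref{fast}, we pass to the limit in \eqref{duh}. It follows that $w$ is a mild solution of
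\[
\partial_sw=\DD:\nabla^2w+Q(\nabla w).
\]
By parabolic regularity $w$ is smooth, with bounded derivatives away from $s=-s_0$.

\emph{Step 3: contradiction.} By the maximum principle, $\|\nabla w(s)\|_\infty$ is nonincreasing in $s$. It therefore suffices to show that it tends to $0$ as $s\downarrow-s_0$. If $s_0<\infty$, this follows from \eqref{early}.

Let $s_0=\infty$. For a unit vector $\xi$, the function $\zeta=\partial_\xi^2w$ satisfies
\[
\partial_s\zeta\ge\DD:\nabla^2\zeta+Q'(\nabla w)\cdot\nabla\zeta+c\zeta^2 .
\]
So $\zeta(s)\ge-1/(c(s-s'))$ for all $s'<s$, and $w(s,\cdot)$ is convex. Comparison with the solutions issued from tangent planes at time $-n$ gives
\[
nQ(\nabla w(-n,y))\le w(0,y)-w(-n,y)\le Cn^{2/3},\qquad n\ge1 .
\]
The last inequality is the limit of \eqref{J}. By (F3), $\|\nabla w(-n)\|_\infty\to0$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec:hom}

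From now on $\kappa_0$ is fixed, and Section~\ref{sec:bounds} is used with $\kappa=\kappa_0$. Choose $\varrho_1\le\kappa_0$ so small that:
\begin{itemize}
\item $[(w,0)]\le\kappa_0^3$ for every $\varrho_1$-Lipschitz function $w$;
\item the plane waves with $|p|\le\varrho_1$ have size at most $\kappa_0/2$, and $c|p|^2\le H_0(p)\le C|p|^2\le\kappa_0^2/2$.
\end{itemize}
Assume $\delta\le\varrho_1^3$. For $|\theta|\le\varrho_1$ let $Z_\theta$ be the solution with datum $(\theta\cdot x,0)$, and let $\zeta_\theta=u_\theta-\theta\cdot x$. By Proposition~\ref{grad}, $\zeta_\theta$ is uniformly Lipschitz in $(t,x)$. By uniqueness, $\zeta_\theta(t,x,\omega)=\zeta_\theta(t,0,\tau_x\omega)$, and $Y[Z_\theta]$ is stationary as well.

The configuration $(\theta\cdot x,r_0(\theta))$ is an upper barrier at level $H_0(\theta)+2\delta$ and a lower barrier at level $H_0(\theta)-2\delta$. Proposition~\ref{comp} gives, for all $t$, $x$ and $\omega$,
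\begin{align}
|\zeta_\theta(t,x)-tH_0(\theta)|&\le2\delta t+C(1+\sqrt t\,),\label{plane}\\
|\zeta_\theta(t,x)-\zeta_{\theta'}(t,x)|&\le C|\theta-\theta'|t+C(1+\sqrt t\,).\label{lipth}
\end{align}

\subsection{The effective Hamiltonian}
For $\alpha>0$ set
\[
\lambda_\theta^\alpha(x)=\int_0^\infty\!\alpha\exp(-\alpha s)\,\dot u_\theta(s,x)\,ds=\alpha^2\!\int_0^\infty\!\exp(-\alpha s)\,\zeta_\theta(s,x)\,ds,
\]
and define $\HH(\theta)=\liminf_{\alpha\to0}\EE\lambda_\theta^\alpha(0)$.

\begin{prop}\label{mean}
For $|\theta|\le\varrho_1$ we have $\limsup_{t\to\infty}\zeta_\theta(t,0)/t\le\HH(\theta)$ almost surely, and $\zeta_\theta(t,0)/t\to\HH(\theta)$ in $L^1(\PP)$. On this ball $\HH$ is convex and Lipschitz, and $|\HH-H_0|\le2\delta$.
\end{prop}

\begin{proof}
Let $|\theta_1|,|\theta_2|\le\varrho_1$ and $\theta=\frac12(\theta_1+\theta_2)$. Put $\lambda^\alpha=\frac12(\lambda^\alpha_{\theta_1}+\lambda^\alpha_{\theta_2})$ and $\lambda=\liminf_{\alpha\to0}\EE\lambda^\alpha(0)$. By \eqref{incr}, $|\lambda|\le C_1\kappa_0^2$. We first show that
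\begin{equation}\label{upper}
\limsup_{t\to\infty}\zeta_\theta(t,0)/t\le\lambda\qquad\text{almost surely.}
\end{equation}

Let $Z^\alpha$ be the time average of $\frac12(Z_{\theta_1}+Z_{\theta_2})$ with density $\alpha\exp(-\alpha s)$. Take $\alpha_j\to0$ realizing the lower limit, such that $Y[Z^{\alpha_j}](0)$ and $\lambda^{\alpha_j}(0)$ converge weakly in $L^2(\PP)$. Since $|\lambda^\alpha(x)-\lambda^\alpha(0)|\le C\alpha|x|$, the second limit is shift invariant. By ergodicity it equals $\lambda$.

By Mazur's lemma, suitable finite convex combinations of the tails of these sequences converge almost surely. By stationarity they converge at every site. Each combination is a time average with a density $\pi$ that satisfies $|\pi'|\le o(1)\pi$ and $\pi(0)=o(1)$. So $\II+\bb\to0$ in \eqref{av0}.

Normalize the phases to vanish at the origin and pass to the limit in \eqref{av0} by dominated convergence. Almost surely, we obtain an upper barrier $W$ at level $\lambda$. Its phase $w$ has a bounded stationary gradient of mean $\theta$, so $w(y)=\theta\cdot y+o(|y|)$ by the ergodic theorem. Proposition~\ref{comp}, with its bound on $m_0(\mu)$, now gives \eqref{upper}.

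Taking $\theta_1=\theta_2$ proves the first assertion. Next, the functions $t\mapsto\alpha\,\EE\zeta_\theta(t/\alpha,0)$ are uniformly Lipschitz. Let $\phi$ be a limit point as $\alpha\to0$. Fatou's lemma gives $\phi(t)\le t\HH(\theta)$, and the definition of $\HH$ gives $\int_0^\infty\exp(-t)\phi(t)\,dt\ge\HH(\theta)$. Hence $\phi(t)=t\HH(\theta)$, that is, $\EE\zeta_\theta(t,0)/t\to\HH(\theta)$. Together with the first assertion and boundedness, this gives convergence in $L^1$.

Now \eqref{upper} says that $\HH$ is midpoint convex. The remaining assertions follow from \eqref{plane} and \eqref{lipth}.
\end{proof}

We extend $\HH$ to a convex Lipschitz function on $\R^d$.

\subsection{General initial data}
Given $\omega$, a radius $\varrho'\le\varrho_1$ and a sequence $\eps\to0$, consider the property
\begin{equation}\label{U}
\eps\sup_{t,|x|\le K/\eps}|\zeta_\theta(t,x)-t\HH(\theta)|\to0\qquad\text{for all }K>0\text{ and }|\theta|\le\varrho' .
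\end{equation}
By \eqref{lipth}, it is enough to check it for countably many $\theta$ and $K$. For each of them the convergence holds in probability, by Proposition~\ref{mean}, stationarity and the Lipschitz bound. So every sequence $\eps\to0$ has a subsequence along which \eqref{U} holds almost surely with $\varrho'=\varrho_1$.

\begin{lemma}\label{red}
Assume \eqref{U} and $\delta\le\varrho'^{\,3}$. Then the conclusion of Theorem~\ref{thm1}(a) holds along the given sequence, for all data of size at most $\varrho'^{\,3}$.
\end{lemma}

\begin{proof}
By Proposition~\ref{grad}, the solutions have size at most $\varrho'$. So the rescaled phases are precompact, and every limit $\overline u$ is Lipschitz with $|\nabla\overline u|\le\varrho'$.

Let a smooth function $\varphi$ touch $\overline u$ from above at $(t_0,y_0)$, with $t_0>0$. Set $\theta=\nabla\varphi(t_0,y_0)$ and $\lambda=\partial_t\varphi(t_0,y_0)$. Then $|\theta|\le\varrho'$. For small $s>0$ and all $y$,
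\[
\overline u(t_0-s,y)\le\overline u(t_0,y_0)-\lambda s+\theta\cdot(y-y_0)+C_\varphi(s^2+|y-y_0|^2).
\]
Apply Proposition~\ref{comp} to $Z^\eps((t_0-s)/\eps+\cdot)$ and $Z_\theta$, with $T=s/\eps$, $h=0$ and $x=\lfloor y_0/\eps\rfloor$. After rescaling, the measures $\mu$ have second moment at most $Cs^2+o(1)$ about $y_0$. This and the uniform Lipschitz bound allow us to replace the rescaled phase by $\overline u$ under the integral. By \eqref{U} we obtain
\[
0\le s\big(\HH(\theta)-\lambda\big)+C_\varphi s^2 .
\]
Hence $\lambda\le\HH(\theta)$. Exchanging the two solutions gives the supersolution inequality. Uniqueness for \eqref{eff} completes the proof.
\end{proof}

\subsection{Almost sure convergence}
Fix $a>0$ such that $[(w,0)]\le\varrho_1^3$ for every $2a$-Lipschitz function $w$. Let $\varrho$ be a small multiple of $a$, and set $\delta_0=\varrho^3$. Fix $|\theta|\le\varrho$ and a subgradient $q$ of $\HH$ at $\theta$. Since $|\HH|\le C\varrho^2$ on the ball of radius $2\varrho$, we have $|q|\le C\varrho$.

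For large $T$ let $z=\lfloor qT\rfloor$. Let $Z^T$ be the solution with datum $(\phi,0)$, where $\phi(x)=\theta\cdot x-a|x-z|$, and define
\[
\xi_T(\omega)=\frac1T\sup_x\Big(\theta\cdot x-a|x|+T\HH(\theta)-u^T(T,x)\Big)_+ .
\]
Then $0\le\xi_T\le C$. We claim that $\EE\xi_T\to0$.

Consider first $|x|\ge KT$, with $K$ large. Let $p=\theta-a(x-z)/|x-z|$. Then $|p|\ge a/2$ and
\[
\phi(y)\ge\phi(x)+p\cdot(y-x)-\frac{a|y-x|^2}{2|x-z|}\qquad\text{for all }y .
\]
Proposition~\ref{comp} for $Z_p$ and $Z^T$, together with \eqref{plane}, gives
\[
u^T(T,x)\ge\phi(x)+T\big(ca^2-2\delta-Ca/K\big)-o(T).
\]
Also $\phi(x)\ge\theta\cdot x-a|x|-Ca\varrho T-C$. So these $x$ do not contribute to $\xi_T$, provided that $\varrho/a$ is small and $K$ and $T$ are large.

For $|x|\le KT$ we use Lemma~\ref{red} with $\varrho'=\varrho_1$ and $\eps=1/T$. Since $\HH(p)\ge\HH(\theta)+q\cdot(p-\theta)$ for all $p$, the function
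\[
\theta\cdot y-a|y-(1-t)q|+t\HH(\theta)
\]
is a subsolution of \eqref{eff}. It therefore lies below the limit of the rescaled $u^T$. Thus every sequence $T\to\infty$ has a subsequence along which $\xi_T\to0$ almost surely. This proves the claim.

Now fix $T$ and an integer $k$. For $0\le j\le k$ let
\[
d_j=\inf_x\big(u_\theta(jT,x)-\theta\cdot x+a|x-(k-j)z|\big).
\]
Then $d_0=0$ and $u_\theta(kT,0)\ge d_k$. Up to the constant $d_j$, the phase $u_\theta(jT,\cdot)$ lies above a translate of $\phi$. Proposition~\ref{comp} and stationarity give
\[
d_{j+1}\ge d_j+T\HH(\theta)-T\xi_T(\tau_{(k-j-1)z}\omega)-C(1+\sqrt T\,).
\]
Sum over $j$ and apply Birkhoff's theorem to $\tau_z$. Since $u_\theta$ is Lipschitz in time,
\[
\EE\Big(\HH(\theta)-\liminf_{t\to\infty}\frac{u_\theta(t,0)}t\Big)_+\le\EE\xi_T+\frac{C(1+\sqrt T\,)}T .
\]
Letting $T\to\infty$ and using Proposition~\ref{mean}, we conclude that $\zeta_\theta(t,0)/t\to\HH(\theta)$ almost surely.

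It remains to make this uniform in space. Given $\eta>0$, the event
\[
G=\{|\zeta_\theta(t,0)-t\HH(\theta)|\le\eta t+t_0\ \text{ for all }t\}
\]
has positive probability for large $t_0$. By the ergodic theorem, almost surely for all small $\eps$, every $x$ with $|x|\le K/\eps$ is within $\eta/\eps$ of a site $x'$ with $\tau_{x'}\omega\in G$. Since $\zeta_\theta$ is Lipschitz and $\eta$ is arbitrary, \eqref{U} holds almost surely with $\varrho'=\varrho$, for the full limit $\eps\to0$. This gives (b), and Lemma~\ref{red} gives (a).\qed

\section{Proof of Theorem~\ref{thm2}}\label{sec:flat}

\subsection{Lower bound}
Fix a small $\eta>0$ and a large $\ell$. Almost surely there is $x_0$ such that $V(x)\ge v^*-\eta$ for $|x-x_0|\le\ell$. Let
\[
w(x)=-\varrho_1\sqrt{\ell^2+|x-x_0|^2},
\]
let $p(x)$ be its gradient as a function on $\R^d$, and set $W=(w,r_0(p))$. Near each site, $W$ differs from a plane wave by $O(1/\ell)$. Hence
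\[
F[W](x)=\big(H_0(p(x))+V(x)\big)e+O(1/\ell).
\]
For $|x-x_0|\le\ell$ we have $H_0(p)+V\ge v^*-\eta$. Elsewhere $H_0(p)\ge c\varrho_1^2\ge2\delta_0$, so $H_0(p)+V\ge v^*$. Thus $W$ is a lower barrier at level $v^*-\eta-C/\ell$.

For $|\theta|\le\varrho_1$ the function $w-\theta\cdot x$ is bounded above. Proposition~\ref{comp} gives $\HH(\theta)\ge v^*-\eta-C/\ell$. Let $\eta\to0$ and $\ell\to\infty$.

\subsection{Upper bound}
Choose $\eta>0$ with $\PP(V(0)\le v^*-\eta)>0$, and call a site $y$ \emph{low} if $V(y)\le v^*-\eta$. Partition $\Z^d$ into cubes of side $\ell$. A cube is \emph{good} if it contains a low site. Let $\mathrm d(x)$ be the least number of sites in good cubes on a nearest-neighbor path from $0$ to $x$.

Let $\mathsf p$ be the probability that a cube is not good. The probability that some self-avoiding path of $k$ cubes, starting at the cube of the origin, has at most $k/2$ good cubes is at most $(4d)^k\mathsf p^{k/2}$. Fix $\ell$ so large that this is summable. By the Borel--Cantelli lemma,
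\begin{equation}\label{fpp}
\mathrm d(x)\ge c|x|/\ell-C_\omega\qquad\text{for all }x,\text{ almost surely.}
\end{equation}

Let $W=(s\,\mathrm d,0)$ with $s>0$ small. Then $[W]\le Cs$, and $Y[W](x)=0$ unless $x+\Lambda$ meets a good cube. Every such $x$ is within distance $C\ell$ of a low site $y$, and then $\sigma(x)\le C_\ell\,\sigma(y)$ for every test function. Therefore
\[
\la\Phi,F[W]\ra\le v^*+(C_\ell s-\eta)\sum_{y\text{ low}}\sigma(y).
\]
For a small deterministic $s$, it follows that $W$ is an upper barrier at level $v^*$.

If $|\theta|\le\theta_0:=\min(\varrho,cs/\ell)$, then $\theta\cdot x-s\,\mathrm d(x)$ is bounded above, by \eqref{fpp}. Proposition~\ref{comp} gives $\HH(\theta)\le v^*$.\qed

\appendix

\section{Linear estimates}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{kernel}]
By (F1), $L(\zeta)-L(0)=O(|\zeta|^2)$ for complex $\zeta$ near $0$. So $L(\zeta)$ has a simple eigenvalue $-\DD\zeta\cdot\zeta+O(|\zeta|^4)$, whose spectral projection tends to $e\otimes e$. Its other eigenvalues stay in a half-plane $\{\operatorname{Re}\le-c\}$. By (F2) and compactness, there is $b_0>0$ such that
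\[
|\exp(tL(k+i\xi))|\le C\exp(-ct|k|^2+Ct|\xi|^2),\qquad k\in[-\pi,\pi]^d,\ |\xi|\le2b_0 .
\]
Shift the contour in the Fourier integral for $P_t$. For $0\le b'\le2b_0$ this gives
\[
|\nabla^jP_t(x)|\le C(1+t)^{-d/2}\big((1+t)^{-1/2}+b'\big)^j\exp(-b'|x|+Cb'^2t).
\]
Taking $b'=b+b_0(1+t)^{-1/2}$ and summing over $x$ proves \eqref{ker}.

Dominated convergence in the Fourier integral gives $t^{d/2}\sup_x|P_t-\gamma_t\,e\otimes e|\to0$. The pointwise bound with $b'=(K+1)/\sqrt t$ controls the tails, and \eqref{llt} follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{slow}]
Let $T$ be large and $\eta=1/T$. For $t\ge T$,
\[
\nabla^2W(t)=\nabla P_T*\nabla W(t-T)+\int_0^T\nabla^2P_s*h(t-s)\,ds .
\]
A translation by $(s,z)$ with $s\le T$ changes $\varpi$ by a factor at most $C\exp(d\eta|z|)$. Also $|\nabla W|\le C|Y[W]|$. Minkowski's inequality and \eqref{ker} give
\[
\|\mathbf 1_{t\ge T}\nabla^2W\|\le CT^{-1/2}\|Y[W]\|+C_T\|h\|.
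\]
By \eqref{even}, the component $r$ of $W$ satisfies $\dot r=Nr+h^r$ plus a finite combination of second differences of $W$. Integrating this equation over $[t-T,t]$ gives
\[
\|\mathbf 1_{t\ge2T}\,r\|\le C\exp(-cT)\|Y[W]\|+C\|\mathbf 1_{t\ge T}\nabla^2W\|+C\|h\|.
\]
These two bounds control $X[W]$ for $t\ge2T$. For $t\le2T$, use $|X[W]|\le C[W(t)]$ and $\varpi(t,x)\le C\varpi(0,x)$. Finally choose $T$ large in terms of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cone}]
We first prove an a priori statement. \emph{Let $M$ be small, and let $\Phi,\mu e\in\KK_M$ satisfy \eqref{adj} with $\sigma\not\equiv0$. Then all inequalities \eqref{conedef} for $\Phi$ are strict.} No summability is assumed here.

Note that $\sigma>0$. By translation and scaling, it suffices to work at $x=0$ with $\sigma(0)=1$. Put $\rho(x)=\exp(dM|x|)$. Then $|\Phi|\le C\rho$, $|\nabla\Phi|\le CM\rho$ and
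\begin{equation}\label{adj2}
-\LL^*\Phi=\nu e+O(M^4\rho),\qquad\nu=\mu/\Theta .
\end{equation}
Lemma~\ref{kernel} also holds for the kernel $P_t^*$ of $\exp(t\LL^*)$. For $|W|\le C\rho$ we have
\begin{equation}\label{rep}
W=P_T^**W+\int_0^TP_s^**(-\LL^*W)\,ds .
\end{equation}

\emph{Step 1: the source.} Pair \eqref{adj2} with $\varphi(Mx)e$, where $\varphi\ge0$ is a fixed smooth bump function. By \eqref{even}, $\LL(\varphi(M\cdot)e)=O(M^2)$. Since $\nu e\in\KK_M$, we get $\nu(0)\le CM^2$. Hence $\nu\le CM^2\rho$ and $|\nabla\nu|\le CM^3\rho$.

\emph{Step 2: the damped component.} Apply \eqref{rep} to $\nabla\Phi$ with $T=M^{-2}$, and take one more difference. By \eqref{ker},
\[
|\nabla^2\Phi|\le C(T^{-1/2}M+T^{1/2}M^3)\rho\le CM^2\rho .
\]
The $r$-component of \eqref{adj2} and the transpose of \eqref{even} now give $N^{\mathsf T}\varsigma(0)=O(M^2)$. So $|\varsigma(0)|<M$ for small $M$.

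\emph{Step 3: the phase component.} Suppose that $\sigma(z)-\sigma(0)=\pm M$ along a sequence $M\to0$. We may assume that the unit vector $z$ and the sign are fixed. Set
\[
W=\Phi\mp M^{-1}\big(\Phi(\cdot+z)-\Phi\big).
\]
Then $|W|\le C\rho$, $W^u\ge0$ and $W^u(0)=0$. Since $\nu e\in\KK_M$,
\[
-\LL^*W=\tilde\nu e+O(M^3\rho),\qquad0\le\tilde\nu\le CM^2\rho .
\]
Fix $a>0$ and take the $u$-component of \eqref{rep} at $x=0$, with $T=aM^{-2}$. For $s\le T$ we have $\rho(x)\le\exp(d\sqrt a\,|x|/\sqrt s)$. So, by \eqref{ker} and \eqref{llt}, the negative part of the $uu$-entry of $P_s^*$ contributes $o(T)M^2=o(1)$ to the integral. The same argument applies to $\Phi$ in place of $W$. Consequently
\[
\sum_x\gamma_T(x)W^u(x)\le o(1),\qquad\sum_x\gamma_T(x)\sigma(x)\le1+o(1).
\]
Along a subsequence, $\sigma(\lfloor\cdot/M\rfloor)$ converges locally uniformly to a positive continuous function $\sigma_\infty$. The first inequality gives $z\cdot\nabla\sigma_\infty=\pm\sigma_\infty$ in the sense of distributions. The second gives $\int\gamma_a\sigma_\infty\le1$ for every $a$.

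But then $\sigma_\infty\ge c\exp(\sqrt a)$ on the unit ball around $\pm\sqrt a\,z$. Hence $\int\gamma_a\sigma_\infty\ge c\,a^{-d/2}\exp(\sqrt a)$, which is a contradiction for large $a$. The a priori statement is proved.

\emph{Step 4: existence.} Work first on the torus $(\Z/n\Z)^d$. Extend $B$ periodically from a box centered at the origin, and replace $\mu$ by the sum of its translates. For $s\in[0,1]$, consider \eqref{adj} with $sB$ and $(1-s)n^{-d}+s\mu$ in place of $B$ and $\mu$. Since $Ae=0$, every solution has $\sum\sigma=1$.

The periodic elements of $\KK_M$ with $\sum\sigma=1$ form a compact set. Let $\mathcal S$ be the set of $s$ for which it contains a solution. Then $\mathcal S$ is closed, and $\Phi=n^{-d}e$ shows that $0\in\mathcal S$.

Let $s\in\mathcal S$. By the a priori statement, no solution lies on the relative boundary of the compact set. So the linear system is injective, since otherwise a line of solutions would meet that boundary. Its solution therefore depends continuously on $s$, and $\mathcal S$ is open. Hence $1\in\mathcal S$.

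As $n\to\infty$, a pointwise subsequential limit solves \eqref{adj} on $\Z^d$, lies in $\KK_M$ and is summable. Pairing \eqref{adj} with $e$ gives $\sum\sigma=1$.

Finally, let $\phi=\min(|\cdot-x|,k)$. Since $|A(\phi^2e)|\le C(1+\phi)$, pairing \eqref{adj} with $\phi^2e$ gives
\[
\la\sigma,\phi^2\ra\le m_x(\mu)^2+C\Theta\big(1+\la\sigma,\phi^2\ra^{1/2}\big).
\]
Letting $k\to\infty$ yields the moment bound.
\end{proof}

\section{Examples}\label{app:ex}

Below, $s(k)=2\sum_j(1-\cos k_j)$, and $y\sim x$ means that $y$ is a nearest neighbor of $x$.

\begin{example}[Ginzburg--Landau lattices and condensates]\label{exCGL}
In \eqref{CGL} write $\psi=\exp(r+i(\varphi-ct))$. Then
\[
\dot r_x+i\dot\varphi_x=(a+ib)\sum_{y\sim x}\Big(\exp\big(r_y-r_x+i(\varphi_y-\varphi_x)\big)-1\Big)+(1+ic)\big(1-\exp(2r_x)\big)+iV(x).
\]
With $u=\varphi-cr$, this has the form \eqref{eq} with $g=Ve$ and $L(0)=\operatorname{diag}(0,-2)$. One computes
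\[
\operatorname{tr}L(k)=-2-2as(k),\qquad\det L(k)=(a^2+b^2)s(k)^2+2(a+bc)s(k),
\]
as well as $\DD=(a+bc)I$ and $Q(p)=(ac-b)|p|^2$. So (F1)--(F3) hold, up to the sign of $u$, when $a\ge0$, $a+bc>0$ and $b\ne ac$. Since $r$ stays bounded, $u$ and $\varphi$ have the same scaling limit.

After rescaling and a shift of frequency, the condensate lattices of \cite{JHER,ME} are the case $a=0$, $b>0$, $c>0$. Theorem~\ref{thm1} also allows small disorder in the gain, the couplings and the nonlinearity.
\end{example}

\begin{example}[Oscillators with inertia]
Consider
\[
\mathsf m\ddot\varphi_x+\dot\varphi_x=V(x)+\sum_{y\sim x}\Gamma(\varphi_y-\varphi_x),
\]
where $\Gamma\in C^3$, $\Gamma(0)=0$, $\Gamma'(0)>0$ and $\Gamma''(0)\ne0$. An instance is $\Gamma(\phi)=\sin(\phi-\alpha)+\sin\alpha$ with $0<|\alpha|<\pi/2$.

Put $r=\dot\varphi-V$ and $u=\varphi+\mathsf mr$. Again $g=Ve$. The eigenvalues of $L(k)$ solve $\mathsf m\lambda^2+\lambda+\Gamma'(0)s(k)=0$. Moreover $\DD=\Gamma'(0)I$ and $Q(p)=\Gamma''(0)|p|^2$. Up to the sign of $u$, both theorems therefore apply for every mass $\mathsf m>0$.
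\end{example}

\end{document}
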